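\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{{\bf Z}}
\def\CC{{\bf C}}
\def\PP{{\bf P}}
\def\DD{{\bf D}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\Z{{\cal Z}}
\def\tr{{\rm tr}\,}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}

\title{\bf A sharp rank bound for first characteristic varieties
and rank two local systems of arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a non-trivial rank one local system on the complement of a
complex arrangement can have first cohomology only if the hyperplanes along
which it ramifies have rank at most four. The same bound holds, up to a twist,
for every rank two local system whose projective monodromy is not virtually
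abelian. Both bounds are attained.
\end{abstract}

\section{\bf Introduction.}

The first characteristic variety of an arrangement $\A$ in $\PP^n$ consists of
the rank one local systems on the complement which have non-zero first
cohomology. It determines the first Betti numbers of all finite abelian covers
of the complement. In particular it determines the monodromy on the first
homology of the Milnor fiber, for any choice of multiplicities of the
hyperplanes. Whether it depends only on the combinatorics of $\A$ is a long
standing question.

Libgober \cite{libgober} obtained restrictions on the eigenvalues of the
monodromy by studying a neighborhood of a single hyperplane (cf. also
\cite{cdo}). They are expressed through the multiplicities of the strata in
this hyperplane. Later work indicates that non-vanishing is much rarer than
these conditions suggest. Papadima and Suciu \cite{ps} computed the monodromy
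for line arrangements with at most triple points and proposed a general
formula. Recently Xie, Yu and Zheng \cite{xyz} proved that for non-concurrent
lines every eigenvalue on first cohomology has order at most five.

Restrictions of another kind involve the rank of the arrangement. The positive
dimensional components through the trivial character come from pencils with at
least three members which are unions of hyperplanes, or equivalently from
multinets (\cite{arapura}, \cite{fy}). Pereira and Yuzvinsky \cite{py} showed
that such a pencil is a linear pullback from $\PP^4$. They found examples in
$\PP^3$, left the case of $\PP^4$ open, and gave similar bounds for positive
dimensional components of characteristic varieties. Besides the components
through the trivial character there are translated ones \cite{suciu}, and there
are isolated points, which need not come from any pencil \cite{artal}.

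In this paper we find the exact bound, and we prove it for all points of the
characteristic variety at once. If $\chi\ne 1$ is a character with non-zero
first cohomology, then the equations of the hyperplanes along which $\chi$
ramifies span a space of dimension at most four. Moreover the cohomology is
that of the localization of $\A$ at the corresponding edge (Theorem
\ref{rankone}). Thus, away from the trivial character, the first characteristic
variety of any arrangement is assembled from those of its localizations of rank
two, three and four. No assumption is made on the multiplicities of the strata,
on the number of hyperplanes or on the order of $\chi$.

The bound is not confined to abelian monodromy. A rank two local system whose
projective monodromy is not virtually abelian is, up to a rank one twist,
pulled back from a subarrangement of rank at most four (Theorem \ref{ranktwo}).
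The same holds for the homomorphism of fundamental groups induced by a
non-constant map to a hyperbolic orbicurve (Corollary \ref{orbi}). Special
cases are the triviality of the monodromy on $H_1$ of the Milnor fiber in rank
at least five and the case of $\PP^4$ in \cite{py}. We do not decide whether
the characteristic variety is combinatorial. Our results reduce that question
to ranks three and four.

All these statements follow from one theorem on multivalued holomorphic maps to
the disk or to the plane (Theorem \ref{main}). As in \cite{libgober}, we work
near one hyperplane $H$. Instead of the homology of this neighborhood we use
the leading coefficient of the map along $H$. The Cauchy inequality forces its
zeros and poles to form a weighted configuration of Sylvester--Gallai type, and
we show that such a configuration is planar (Theorem \ref{sg}). This last step
extends a theorem of Kelly \cite{kelly}. It uses the isotropic position of
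Barthe \cite{barthe} and Forster \cite{forster}. The idea of proving
Sylvester--Gallai theorems by a rescaling followed by a second moment estimate
is taken from \cite{bdwy} and \cite{dsw} (cf. also \cite{kl}).

\section{\bf Preliminaries.}

\paragraph{2.1.}
Let $\A$ consist of $d$ hyperplanes $H=\{l_H=0\}$ in $\PP^n$ and let $U$ be its
complement. The {\it rank} of a subset of $\A$ is the dimension of the span of
its forms $l_H$. We often view the hyperplanes as points of the dual projective
space. The group $\pi_1(U)$ is normally generated by the meridians $\mu_H$, and
$H_1(U,\ZZ)$ is generated by them with the single relation $\sum\mu_H=0$.

The {\it support} of a homomorphism defined on $\pi_1(U)$ is the set of $H$ for
which the image of $\mu_H$ is non-trivial. The homomorphism factors through the
fundamental group of the complement of $\B\subset\A$ if and only if its support
lies in $\B$.

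Let $X$ be an edge of codimension two and let $B$ be a small ball about a
generic point of $X$. Multiplying the two coordinates transversal to $X$ by
$e^{it}$, $0\le t\le 2\pi$, gives a loop $\gamma_X$. It is central in
$\pi_1(B\cap U)$ and homologous to $\sum_{H\supset X}\mu_H$.

\paragraph{2.2.}
Let $\Omega$ be either the disk $\DD$ with the Poincar\'e metric or $\CC$ with
the Euclidean metric, and let $G$ be its group of holomorphic isometries. By a
{\it developing map} we mean a non-constant holomorphic map $f$ from the
universal cover of $U$ to $\Omega$ which is equivariant for a homomorphism
$\tau:\pi_1(U)\to G$. If $\Omega=\CC$ we require in addition that the image of
$\tau$ does not consist only of translations, and that for some constant $C$
\begin{equation}\label{growth}
|df|\le C\sum_{H,K\in\A}|d\log (l_H/l_K)|
\end{equation}
on all tangent vectors of $U$. The image of $\tau$ need not be discrete. We
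regard $f$ as a multivalued function on $U$, or on the cone over $U$.

An element of $G-\{1\}$ with a fixed point in $\Omega$ will be called a
{\it rotation}. If $\Omega=\CC$, the remaining elements of $G-\{1\}$ are
translations. If $\Omega=\DD$, then $\tau(\mu_H)$ is trivial, a rotation or
parabolic. Indeed, by the Schwarz lemma its translation length is at most the
Poincar\'e length of any loop going once around the puncture of a disk
transversal to $H$, and these lengths tend to zero.

The centralizer in $G$ of a rotation is the stabilizer of its fixed point. The
centralizer of a parabolic element is the one-parameter group containing it. In
both cases all non-trivial elements of the centralizer have that same
centralizer.

\paragraph{2.3.}
For a character $\chi:\pi_1(U)\to\CC^*$ let $\CC_\chi$ be the corresponding
local system.

\begin{prop}\label{exist}
Suppose that $\A$ has rank $n+1$, that $\chi\ne1$ and that
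$H^1(U,\CC_\chi)\ne0$. Then there is a developing map to $\CC$ such that the
support of $\tau$ contains the support of $\chi$.
\end{prop}

\noindent{\bf Proof.} The set of characters with non-zero $H^1$ is a finite
union of translates of subtori by torsion points (\cite{arapura}, \cite{acm},
\cite{bw}). Torsion points are therefore Zariski dense in a component
containing $\chi$. Being non-trivial on a given meridian is an open condition,
so we may assume that $\chi$ has finite order $N$.

Let $V\to U$ be the cyclic cover defined by $\chi$. By \cite{deligne} we have
$H^1(V,\CC)=F^1+\overline{F^1}$. Here $F^1$ is the space of $1$-forms with
logarithmic poles on a normal crossing compactification of $V$, and these forms
are closed. Hence there is a non-zero logarithmic form $\omega$ on which the
deck group acts by $\chi$ or by $\chi^{-1}$. Its primitive $f$ is equivariant
for an action by isometries with linear part $\chi^{\pm1}$.

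It remains to check (\ref{growth}). Blow up all edges of $\A$ in order of
increasing dimension. The resulting compact manifold is covered by charts with
coordinates $t_j=l_j/l_{j-1}$, where $l_0,\dots,l_n$ is a basis chosen among
the $l_H$, and in such a chart $U$ is given by $\prod t_j\ne0$ (cf.
\cite{dp}). Near a given point put $t_j=z_j^N$ for those $t_j$ which vanish
there. The cover becomes trivial and each determination of $\omega$ becomes a
form with logarithmic poles along $\prod z_j=0$. So $\omega=\sum a_j\,d\log t_j$
with locally bounded $a_j$, and (\ref{growth}) follows by compactness.
\hfill$\Box$

\paragraph{2.4.}
We shall use the following form of Liouville's theorem. Norms of derivatives
are taken in the metric of $\Omega$.

\begin{lemm}\label{liouville}
Let $\varphi$ be a multivalued holomorphic map from the complement of a finite
set in $\PP^1$ to $\Omega$, with monodromy in $G$. Suppose that
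$\|d\varphi/dt\|$ is bounded near every puncture with at most one exception,
where it is $O(1/|t|)$. Here $t$ is a local coordinate centered at the
puncture. Then $\varphi$ is constant.
\end{lemm}

\noindent{\bf Proof.} Choose an affine coordinate $z$ with the exceptional
puncture, if any, at infinity. The function $\log\|d\varphi/dz\|$ is single
valued. Up to a constant it equals $\log|\varphi'|$ or
$\log|\varphi'|-\log(1-|\varphi|^2)$, so it is subharmonic. It is bounded above
near the finite punctures and hence extends subharmonically to $\CC$. It tends
to $-\infty$ at infinity, so it is identically $-\infty$. \hfill$\Box$

\paragraph{2.5.}
Finally we need isotropic position (\cite{barthe}, \cite{forster}). We include
the proof of the approximate version used below. Given a Hermitian metric,
$\Pi_\sigma$ denotes the orthogonal projector onto the one-dimensional subspace
$\sigma$.

\begin{lemm}\label{isotropic}
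Let $\Sigma$ be a set of $s>0$ points of $\PP^{r-1}$ such that every subspace
$W\subset\CC^r$ contains at most $s\dim W/r$ of them. Then there are Hermitian
metrics on $\CC^r$ for which the Hilbert--Schmidt norm of
$\sum_{\sigma\in\Sigma}\Pi_\sigma-\frac sr I$ is arbitrarily small.
\end{lemm}

\noindent{\bf Proof.} Fix vectors representing the points. For a positive
Hermitian form $h$ put
$$\Phi(h)=\sum_{\sigma}\log h(\sigma,\sigma)-\frac sr\log\det h .$$
Number the vectors so that $h(\sigma_i,\sigma_i)$ is non-decreasing, and let
$i_j$ be the first index at which their span has dimension $j$. By assumption
$i_j-1\le (j-1)s/r$. So the step function
$t\mapsto\log h(\sigma_{\lceil t\rceil},\sigma_{\lceil t\rceil})$ on $(0,s]$ is
at least $\log h(\sigma_{i_j},\sigma_{i_j})$ for $t>(j-1)s/r$. Integrating, we
get
$$\sum_\sigma\log h(\sigma,\sigma)\ge
\frac sr\sum_{j=1}^r\log h(\sigma_{i_j},\sigma_{i_j}).$$
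Since $\Sigma$ contains only finitely many bases, Hadamard's inequality shows
that $\Phi$ is bounded below. The space of positive forms is complete in its
invariant metric, so the gradient of $\Phi$ takes arbitrarily small values.
This gradient is $\sum\Pi_\sigma-\frac srI$. \hfill$\Box$

\section{\bf A weighted Sylvester--Gallai theorem.}

Let $\Sigma\neq\emptyset$ and $\Theta$ be disjoint finite subsets of a complex
projective space, and let each $\theta\in\Theta$ carry a real weight
$e_\theta>0$. For a line $P$ put
$$a_P={\rm Card}(P\cap\Sigma),\qquad b_P=\sum_{\theta\in P\cap\Theta}e_\theta .$$

\begin{theo}\label{sg}
Suppose that $b_P\le a_P-1$ for every line $P$ meeting $\Sigma$, with equality
whenever $a_P=2$. Then $\Sigma\cup\Theta$ spans a projective space of dimension
at most two.
\end{theo}

For $\Theta=\emptyset$ the hypothesis says that no line contains exactly two
points of $\Sigma$, and the statement is Kelly's theorem.

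\medskip
\noindent{\bf Proof.} A line joining a point of $\Theta$ to a point of $\Sigma$
has $b_P>0$, so it contains a second point of $\Sigma$. In particular $\Theta$
lies in the span of $\Sigma$. Suppose that the theorem fails. Intersecting both
sets with a $\PP^3$ spanned by points of $\Sigma$ preserves the hypothesis, so
we may assume that the ambient space is $\PP^3$ and that $\Sigma$ spans it. Let
$s\ge4$ be the number of points of $\Sigma$.

We claim that a plane $W$ contains at most $s/2$ points of $\Sigma$. Suppose
first that some $\theta\in\Theta$ is outside $W$. Each line joining $\theta$ to
a point of $\Sigma\cap W$ contains a point of $\Sigma-W$, and different lines
give different points. Suppose next that $\Theta\subset W$, and take
$\sigma_0\in\Sigma-W$. A line joining $\sigma_0$ to a point of $\Sigma\cap W$
has $b_P=0$, hence $a_P\ge3$. So it contains a point of $\Sigma-W$ other than
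$\sigma_0$. This proves the claim. It follows that a line also contains at most
$s/2$ points, and Lemma \ref{isotropic} applies with $r=4$.

For a Hermitian metric on $\CC^4$ put $A=\sum_\Sigma\Pi_\sigma$,
$B=\sum_\Theta e_\theta\Pi_\theta$ and
$$N=\tr(A^2)+2\,\tr(AB)-\frac14\left(s^2+2s\,\tr B\right).$$
With $D=A-\frac s4I$ we have $N=\tr(D^2)+2\,\tr(DB)$. The norm of $B$ is at
most $\sum e_\theta$ in any metric. So by Lemma \ref{isotropic} the number $N$
can be made arbitrarily close to zero.

On the other hand,
$$N=\sum_{\sigma,\sigma'}\Big(\tr\Pi_\sigma\Pi_{\sigma'}-\frac14\Big)
+2\sum_{\sigma,\theta}e_\theta\Big(\tr\Pi_\sigma\Pi_\theta-\frac14\Big).$$
The terms with $\sigma=\sigma'$ contribute $3s/4$. Every other pair lies on a
unique line, and this line has $a_P\ge2$. Fix such a line and write $a=a_P$,
$b=b_P$. Let $A_P$ and $B_P$ be the parts of the sums $A$ and $B$ coming from
its points. The contribution of $P$ is
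$$N_P=\tr(A_P+B_P)^2-\tr B_P^2-a-\frac14\left(a^2-a+2ab\right).$$
The operator $A_P+B_P$ is Hermitian of rank two with trace $a+b$, so
$\tr(A_P+B_P)^2\ge(a+b)^2/2$. The operator $B_P$ is positive semidefinite with
trace $b$, so $\tr B_P^2\le b^2$. Therefore
$$4N_P\ge a(a-3)+2b(a-b).$$
If $a\ge3$, both terms on the right are non-negative. If $a=2$, then $b=1$ and
the right hand side is zero. Thus $N\ge3s/4$ for every metric, which is a
contradiction. \hfill$\Box$

\section{\bf Bounds on the rank of the support.}

\begin{theo}\label{main}
The support of the monodromy $\tau$ of a developing map has rank at most four.
\end{theo}

\noindent{\bf Proof.} We may assume that $n\ge4$. We first attach an exponent
$\alpha$ to each hyperplane whose monodromy is a rotation or is parabolic. If
some hyperplane has $\alpha<1$, the leading coefficient of $f$ along it gives a
configuration as in Theorem \ref{sg} (Steps 2--4). Otherwise such a
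configuration is obtained from the poles of $df$ (Step 5).

\medskip
{\it Step 1: expansion along a hyperplane.} Suppose that $\tau(\mu_H)$ is a
rotation, or that $\Omega=\DD$ and it is parabolic. Choose linear coordinates
$(y,u)\in\CC\times\CC^n$ with $H=\{y=0\}$. Let $\Lambda$ be a set of pairwise
non-proportional linear forms in $u$ defining the hyperplanes $H\cap K$ of $H$,
for $K\in\A-\{H\}$. After rescaling the $l_K$ and $y$ we can write
$$l_K=\lambda_K(u)+c_Ky,\qquad \lambda_K\in\Lambda,\quad |c_K|\le1/2.$$
Put $\delta(u)=\min_{\lambda\in\Lambda}|\lambda(u)|$ and
$$M=\{u:\delta(u)>0\},\qquad T=\{(y,u):0<|y|<\delta(u)\}.$$
The set $T$ lies in the cone over $U$, and $|y\,\partial_y\log l_K|\le1$ on it.
It is homeomorphic to the product of $M$ and a punctured disk. So $\mu_H$ is
central in $\pi_1(T)$, and $\tau(\pi_1(T))$ lies in the centralizer $G_H$ of
$\tau(\mu_H)$.

In the case of a rotation, move its fixed point to $0$ and put $w=f$. In the
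parabolic case, identify $\DD$ with the upper half plane so that the fixed
point is $\infty$, and put $w=\exp(if)$. Then $G_H$ multiplies $w$ by constants
of modulus one. Hence on $T$ we have a Laurent expansion
$$w=\sum_\nu g_\nu(u)\,y^\nu,$$
where $\nu$ runs over a coset of $\ZZ$ in the real numbers. If $\Omega=\DD$,
then $|w|<1$. If $\Omega=\CC$, then $y\,\partial_yw$ is bounded on $T$ by
(\ref{growth}). Apply the Cauchy inequality on the circles $|y|=r<\delta(u)$.
Letting $r\to0$ shows that no negative $\nu$ occurs.

Let $\alpha$ be the least exponent which occurs, and put $g=g_\alpha$. If
$\alpha$ were zero, $w$ would be holomorphic and non-zero at a generic point of
$H$, and $\tau(\mu_H)$ would be trivial. So $\alpha>0$. Letting
$r\to\delta(u)$ gives a constant $C'$ such that
\begin{equation}\label{cauchy}
|g(u)|\le C'\,\delta(u)^{-\alpha}\qquad\mbox{for all } u\in M.
\end{equation}
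For a rotation, $\alpha$ is not an integer. In the parabolic case, multiplying
$f$ by a positive constant multiplies $\alpha$ by that constant, and we
normalize so that $\alpha=1/2$.

The function $g$ is multivalued on $M$ and its monodromy is a unitary
character. Dividing it by suitable real powers of the forms
$\lambda\in\Lambda$ makes it single valued. We have
$|g(tu)|=|t|^{-\alpha}|g(u)|$, because $f$ is pulled back from $U$. Together
with (\ref{cauchy}) and the Riemann extension theorem this gives
\begin{equation}\label{factor}
g=z\prod_{\lambda\in\Lambda}\lambda^{\alpha e_\lambda},\qquad
e_\lambda\ge-1,\qquad \deg z+\alpha\sum e_\lambda=-\alpha .
\end{equation}
Here the $e_\lambda$ are real and $z$ is a homogeneous polynomial divisible by
no $\lambda\in\Lambda$.

In Steps 2--4 we assume that $\alpha<1$ for some $H$, and we fix this $H$.

\medskip
{\it Step 2: the exponents $e_\lambda$.} We claim that each $e_\lambda$ is
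either equal to $-1$ or non-negative, and that $e_\lambda\ne0$ if
$\lambda=\lambda_K$ for some $K$ in the support of $\tau$.

Consider the edge $X=\{y=\lambda=0\}$ and a small ball $B$ about a generic
point of it. The loop $\gamma_X$ can be drawn in $B\cap T$, so
$\tau(\gamma_X)\in G_H$. By (\ref{factor}), continuation along this loop
multiplies $w$ by $\exp(2\pi i\alpha(1+e_\lambda))$.

If $\tau(\gamma_X)=1$, then $\alpha(1+e_\lambda)$ is a non-negative integer.
Hence $e_\lambda=-1$ or $e_\lambda\ge1/\alpha-1>0$, and the claim holds.

Suppose that $\tau(\gamma_X)\ne1$. Its centralizer is then $G_H$. Since
$\gamma_X$ is central in the local fundamental group at $X$, the image of this
whole group lies in $G_H$. So $w$ continues to the complement of the
hyperplanes in $B$, with monodromy a unitary character. At the points lying on
only one hyperplane $K$ it is either bounded or, by (\ref{growth}), of size
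$O(\log(1/|l_K|))$. By the theorems of Riemann and Hartogs,
$$w=h\prod_{K\supset X}l_K^{\beta_K},\qquad\beta_K\ge0,$$
with $h$ holomorphic on $B$ and divisible by no $l_K$. As in Step 1, we have
$\beta_K>0$ when $K$ is in the support of $\tau$. Comparison of the leading
terms in $y$ gives $\beta_H=\alpha$ and
$$\alpha e_\lambda\ge\sum_{K\supset X,\ K\ne H}\beta_K .$$
This proves the claim.

\medskip
{\it Step 3: a relation on each line.} In the projective space of linear forms
in $u$ put
$$\Sigma=\{\lambda\in\Lambda:e_\lambda=-1\},\qquad
\Theta=\{\lambda\in\Lambda:e_\lambda>0\},$$
and give $\Theta$ the weights $e_\lambda$. By (\ref{factor}) some exponent is
negative, so $\Sigma\ne\emptyset$.

Fix $\sigma\in\Sigma$. Near a point of $\{\sigma=0\}$ at which no other form of
$\Lambda$ vanishes, we have $\delta=|\sigma|$. Multiplying (\ref{cauchy}) by
$|\sigma|^\alpha$, we find that at all such points
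$$|z|\prod_{\lambda\ne\sigma}|\lambda|^{\alpha e_\lambda}\le C'.$$
On $\{\sigma=0\}$ the left hand side is non-zero and homogeneous of degree
zero. Write it as a constant times $\prod|q_j|^{n_j}$, with pairwise
non-proportional irreducible polynomials $q_j$ and real exponents $n_j$.
Boundedness gives $n_j\ge0$, and homogeneity gives $\sum n_j\deg q_j=0$. So all
$n_j$ vanish.

Let $P$ be a line through $\sigma$. The forms in $P-\{\sigma\}$ restrict on
$\{\sigma=0\}$ to multiples of one linear form $q$, and no form outside $P$
does so. Let $k$ be the multiplicity of $q$ in the restriction of $z$. The
vanishing of the exponent of $q$ reads
\begin{equation}\label{line}
b_P+\frac k\alpha=a_P-1,\qquad k\in\{0,1,2,\dots\}.
\end{equation}

\medskip
{\it Step 4: conclusion when $\alpha<1$.} By (\ref{line}) we have
$b_P\le a_P-1$ for every line meeting $\Sigma$. If $a_P=2$, then
$k\le\alpha<1$, so $k=0$ and $b_P=1$. By Theorem \ref{sg} the forms in
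$\Sigma\cup\Theta$ span a vector space of dimension at most three. By Step 2
this space and $y$ together span a space containing $l_K$ for every $K$ in the
support of $\tau$. So the support has rank at most four.

\medskip
{\it Step 5: the remaining case.} Now no meridian is parabolic, and $\alpha>1$
for every hyperplane whose monodromy is a rotation. Let $\B$ be the set of
these hyperplanes. Let $\Z$ be the rest of the support. It is empty if
$\Omega=\DD$, and otherwise its meridians act by non-zero translations.

Let $K\in\A-\Z$. Then $\|df\|$ is locally bounded at the points of $K$ which
lie on no other hyperplane. For $K\in\B$ this follows from $\alpha>1$. If
$\tau(\mu_K)=1$, then near such a point $f$ is single valued and bounded or of
logarithmic growth, so it extends to a holomorphic map to $\Omega$. Since $f$
is non-constant on a generic line, Lemma \ref{liouville} shows that
$\Z\ne\emptyset$. Hence $\Omega=\CC$, and $\B\ne\emptyset$ by the definition of
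a developing map.

We claim that for $H\in\B$ and $K\in\Z$ the edge $X=H\cap K$ lies in at least
two members of $\B$ and in at least two members of $\Z$. The element
$\tau(\gamma_X)$ commutes with a rotation and with a non-zero translation, so
it is trivial. Its linear part is the product of the linear parts of the
meridians at $X$. This gives a second member of $\B$.

For the other assertion take a small two-dimensional ball transversal to $X$ at
a generic point, and blow up its center. Let $E$ be the exceptional line,
punctured at the strict transforms of the hyperplanes. Since $\tau(\gamma_X)=1$
and $f$ has logarithmic growth, $f$ extends holomorphically across $E$ away
from the punctures. Its restriction $\varphi$ to $E$ has a non-zero translation
in its monodromy, so it is not constant. At the puncture given by a hyperplane
$K'$, take coordinates $(v,t)$ in which $E$ is $v=0$ and the strict transform
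of $K'$ is $t=0$. The maximum principle in $v$ gives, for a small fixed
$\epsilon$,
$$|\varphi'(t)|\le\max_{|v|=\epsilon}|\partial_tf(v,t)| .$$
The right hand side is bounded if $K'\notin\Z$, and it is $O(1/|t|)$ by
(\ref{growth}) if $K'\in\Z$. By Lemma \ref{liouville} at least two punctures
come from $\Z$. This proves the claim.

In the dual space, therefore, every line joining a point of $\B$ to a point of
$\Z$ contains at least two points of each set. In particular $\B$ lies in the
span of $\Z$. Fix $H\in\B$ and let $\Sigma$ be the image of $\Z$ under the
projection from $H$. Let $K_1,K_2\in\Z$ have different images. Choose
$H'\in\B-\{H\}$ on the line $HK_2$, and then $K_3\in\Z-\{K_1\}$ on the line
$H'K_1$. The latter line does not pass through $H$. So the images of $K_1$,
$H'$ and $K_3$ are three distinct collinear points, and $H'$ has the same image
as $K_2$. Thus no line contains exactly two points of $\Sigma$. By Theorem
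\ref{sg} with $\Theta=\emptyset$, the set $\Sigma$ has rank at most three.
Hence $\B\cup\Z$ has rank at most four. \hfill$\Box$

\medskip
For a character $\chi$ let $\A_\chi$ be the set of $K\in\A$ such that $l_K$
lies in the span of the forms of the support of $\chi$. It is the localization
of the cone over $\A$ at an edge. Let $U_\chi$ be the complement of $\A_\chi$
in $\PP^n$.

\begin{theo}\label{rankone}
Let $\chi\ne1$ be a character of $\pi_1(U)$. The restriction map
$H^1(U_\chi,\CC_\chi)\to H^1(U,\CC_\chi)$ is an isomorphism, and both groups
vanish if the support of $\chi$ has rank at least five.
\end{theo}

\noindent{\bf Proof.} Adding hyperplanes does not change the support of $\chi$.
It induces a surjection of fundamental groups, and hence an injection on $H^1$.
So for the vanishing we may assume that $\A$ has rank $n+1$. It then follows
from Proposition \ref{exist} and Theorem \ref{main}.

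It remains to show that the restriction map is surjective. A cocycle is the
same as a homomorphism $\tau$ from $\pi_1(U)$ to the affine group of $\CC$ with
linear part $\chi$. Let $K\notin\A_\chi$ and let $H$ be in the support of
$\chi$. No other member of this support contains $X=H\cap K$, so
$\chi(\gamma_X)\ne1$. The image of a meridian of $K$ near $X$ is a translation
commuting with $\tau(\gamma_X)$, and so it is trivial. Hence $\tau$ factors
through $\pi_1(U_\chi)$. \hfill$\Box$

\begin{coro}\label{milnor}
Let $m_H$ be positive integers without a common factor and let $F$ be the
Milnor fiber of $\prod l_H^{m_H}$. If $\xi\ne1$ is an eigenvalue of the
monodromy on $H_1(F,\CC)$, then the hyperplanes with $\xi^{m_H}\ne1$ have rank
at most four. In particular, for a reduced arrangement of rank at least five
the monodromy on $H_1(F,\CC)$ is trivial and $b_1(F)=d-1$.
\end{coro}

\noindent{\bf Proof.} The fiber $F$ is a cyclic cover of $U$ and the monodromy
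generates its deck group (cf. \cite{libgober}). The eigenspace of $\xi$ has the
dimension of $H^1(U,\CC_\chi)$, where $\chi(\mu_H)=\xi^{m_H}$. This character
is trivial only for $\xi=1$. \hfill$\Box$

\begin{coro}\label{orbi}
Let $U\to Y$ be a non-constant morphism to a hyperbolic orbicurve. Then
$\pi_1(U)\to\pi_1^{orb}(Y)$ factors through the complement of a subarrangement
of rank at most four. In particular, a pencil without fixed components which
has three members supported on unions of hyperplanes is a linear pullback from
a projective space of dimension at most three.
\end{coro}

\noindent{\bf Proof.} The lift of the morphism to the universal covers is a
developing map to $\DD$, and $\pi_1^{orb}(Y)$ acts faithfully on $\DD$. For the
pencil take $\A$ to be the set of components of the three members, and take
$Y=\PP^1-\{0,1,\infty\}$. Every meridian then has non-trivial image.
\hfill$\Box$

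\section{\bf Local systems of rank two.}

We use the classification of Corlette and Simpson \cite{cs}, in the form given
by Loray, Pereira and Touzet \cite[Corollary B]{lpt}, which needs no condition
at infinity. Let $U$ be smooth and quasi-projective and let
$\rho:\pi_1(U)\to SL_2(\CC)$ have an image which is not virtually abelian. Then
the projectivization of $\rho$ factors through one of the following:
\begin{itemize}
\item[(a)] a morphism from $U$ to an orbicurve;
\item[(b)] a morphism from $U$ to a polydisk Shimura modular orbifold
$\DD^k/\Gamma$, followed by one of its tautological representations.
\end{itemize}
In (b), $\Gamma$ is an arithmetic unitary subgroup of $GL_2(L)$, for a totally
imaginary quadratic extension $L$ of a totally real field. Its actions on the
factors of $\DD^k$, as well as its tautological projective representations, are
induced by embeddings of $L$ in $\CC$.

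\begin{theo}\label{ranktwo}
Let $U$ be the complement of an arrangement and let
$\rho:\pi_1(U)\to GL_2(\CC)$ be a representation whose image in $PGL_2(\CC)$ is
not virtually abelian. Then the set $\B$ of hyperplanes with non-scalar
monodromy has rank at most four. The representation $\rho$ is the tensor
product of a character and a representation of the fundamental group of the
complement of $\B$.
\end{theo}

\noindent{\bf Proof.} Since $H_1(U,\ZZ)$ is free, $\det\rho$ has a square root.
After a twist we may thus assume that $\rho$ takes values in $SL_2(\CC)$. The
morphism in (a) or (b) is non-constant, because the projective image of $\rho$
is infinite.

In case (a) the group of the orbicurve is not virtually abelian. So the
orbicurve is hyperbolic and Corollary \ref{orbi} applies.

In case (b) lift the morphism to an equivariant map from the universal cover of
$U$ to $\DD^k$. One of its coordinates is non-constant, and it is a developing
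map. An element of $\Gamma$ acts trivially on a given factor exactly when it is
scalar. The same condition describes the kernel of a tautological projective
representation. Hence the monodromy of this developing map has support $\B$,
and Theorem \ref{main} applies.

Finally $\B\ne\emptyset$, so there is a character equal to the scalar
$\rho(\mu_K)$ on $\mu_K$ for all $K\notin\B$. Dividing $\rho$ by it gives a
representation with support $\B$. \hfill$\Box$

\section{\bf Remarks and Examples}

\begin{exam} {\rm The bound four is attained in Theorems \ref{main},
\ref{rankone} and \ref{ranktwo}. For $m\ge2$ let $\A$ be the monomial
arrangement in $\PP^3$ formed by the linear factors of
$p_{ij}=x_i^m-x_j^m$, $1\le i<j\le4$ (cf. \cite{py}). It has rank four. The
identity
$$p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$$
defines a morphism $U\to\PP^1-\{0,1,\infty\}$. It is surjective on fundamental
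groups, as one sees already near a generic point of the line $x_1=x_2=x_3$.
Pulling back characters which are non-trivial at the three punctures gives
characters with support $\A$ and non-zero $H^1$. Among them are the characters
which give the primitive cube roots of unity as eigenvalues for the Milnor
fiber. Pulling back the uniformizing representation gives a Zariski dense
representation in $SL_2(\CC)$ with no scalar meridian.}
\end{exam}

\begin{exam} {\rm Theorem \ref{rankone} has no analogue for $H^2$. For $m\ge2$
and $n\ge2$ let $\A$ be defined by $\prod_{i=1}^n(x_i^m-x_0^m)$. It has rank
$n+1$. Let $\chi$ send every meridian to the same $m$-th root of unity
$\xi\ne1$, and put $D=U\cap\{x_0=0\}$. The local system is trivial on $D$, and
$U-D$ is a product of $n$ punctured lines. By the K\"unneth formula
$H^1(U-D,\CC_\chi)=0$. The Gysin sequence then embeds $H^0(D,\CC)$ in
$H^2(U,\CC_\chi)$.}
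\end{exam}

\begin{rem} {\rm The assumption on the image in Theorem \ref{ranktwo} cannot be
dropped. A sum of two characters can have non-scalar monodromy around every
hyperplane of an arrangement of any rank.}
\end{rem}

\begin{rem} {\rm By Theorem \ref{rankone}, the first Betti number of a connected
cover of $U$ with finite abelian deck group $Q$ is
$$d-1+\sum_\chi\dim H^1(U_\chi,\CC_\chi),$$
where $\chi$ runs over the non-trivial characters of $Q$ whose support has rank
at most four. If $\dim H^1(U,\CC_\chi)$ differs for two arrangements with the
same intersection lattice, then it differs already for a pair of corresponding
localizations of rank three or four. We do not know whether such a pair exists,
nor whether the monomial arrangements are the only supports of rank four.}
\end{rem}

\end{document}
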